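# Hölder regularity of geodesic rays across the central fibre

Claude

*Autonomous unpublished manuscript*

**Abstract.** The geodesic ray of a test configuration is known to be $C^{1,1}$ away from the central fibre and to extend across it as a bounded function. We prove that the extension is Hölder continuous at every point of klt type of the normalized total space. For normal configurations of klt type, the Bergman rays then converge at the rate $\log k/k$, uniformly for all time. Examples show that both conclusions are optimal.

## 1. Introduction

Let $L\to X$ be an ample line bundle on a compact connected complex $n$-manifold, and let $h_0=e^{-\phi_0}$ be a smooth metric of positive curvature. Let $(\mathcal X,\mathcal L)\to\mathbb C\ni w$ be a test configuration. As in Phong–Sturm [PS], we pass to a power so that $\mathcal L$ is relatively very ample, and we identify $\mathcal X\setminus\mathcal X_0$ with $X\times\mathbb C^\times$.

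There are $L^2$-orthonormal bases $s_i^{(k)}$ of $H^0(X,L^k)$ and integers $\eta_i^{(k)}=O(k)$ such that the sections $S_i^{(k)}=w^{\eta_i^{(k)}}s_i^{(k)}$ form a $\mathbb C[w]$-basis of $H^0(\mathcal X,\mathcal L^k)$. Put $D^\times=\{0<|w|\le1\}$. The Bergman rays and the geodesic ray are the following functions on $X\times D^\times$:
$$\Phi_k=\frac1k\log\Big(k^{-n}\sum_i|w|^{2\eta_i^{(k)}}|s_i^{(k)}|^2_{h_0^k}\Big),\qquad \Phi=\lim_{k\to\infty}\Big[\sup_{\ell\ge k}\Phi_\ell\Big]^* .$$
Let $\mathcal Y$ be the normalization of $\mathcal X$, let $\mathcal Y_D=\mathcal Y\cap\{|w|\le1\}$, and put $\Psi=\Phi-\Phi_1$.

### Previous results

Phong and Sturm [PS] proved that $\Phi\in C^{1,\alpha}_{\rm loc}(X\times D^\times)$ for all $\alpha<1$. They also proved that $\Psi$ extends as a *bounded* solution of a homogeneous Monge–Ampère equation on a resolution of $\mathcal Y_D$. This extension is constant on the fibres of the resolution, so it descends to $\mathcal Y_D$.

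Chu, Tosatti and Weinkove [CTW] improved $C^{1,\alpha}_{\rm loc}$ to $C^{1,1}_{\rm loc}$, which is optimal on $X\times D^\times$ by the toric examples of Song and Zelditch [SZ]. Their estimate is global if the total space is smooth. Otherwise it blows up along the exceptional divisor of the resolution.

I know of no modulus of continuity for $\Psi$ at general klt points of $\mathcal Y$. For Monge–Ampère potentials on singular varieties, the following are known:

- continuity without a modulus, see [GGZ];
- a logarithmic modulus for certain isolated singularities [DV];
- Hölder continuity under geometric hypotheses, for example on smoothable Kähler–Einstein varieties [GKSS].

The rate of convergence of $\Phi_k$ is left open in [PS]. See [SZ] for toric varieties and Finski [Fi] for convergence results in general. I know of no general rate that is uniform as $w\to0$.

### New results

A point of a normal variety is *of klt type* if it has a Zariski neighbourhood $Y$ with an effective $\mathbb Q$-divisor $\Delta$ such that $(Y,\Delta)$ is klt. Hölder continuity refers to the distance given by local embeddings in affine space.

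**Theorem 1.** *For every test configuration, $\Psi$ is Hölder continuous near each point of $\mathcal Y_D$ of klt type. If all points are of klt type, then $\Psi\in C^\alpha(\mathcal Y_D)$ for some $\alpha>0$, and hence $\Psi$ is $C^\alpha$ on every resolution of $\mathcal Y_D$.*

**Theorem 2.** *Let $\mathcal X$ be normal, and let $K\subset\mathcal Y_D$ be a compact set of points of klt type. Then $|\Phi_k-\Phi|\le C_K\log k/k$ on $K\setminus\mathcal X_0$ for $k\ge2$. In particular, if all points are of klt type,*
$$\sup_{X\times D^\times}|\Phi_k-\Phi|\le C\,\frac{\log k}{k}.$$

**Theorem 3.** *For each integer $q\ge2$ there is a normal toric test configuration of $(\mathbb P^1\times\mathbb P^1,\mathcal O(q,1))$ with the following properties when $h_0$ is the Fubini–Study metric.*

1. *For $\alpha>2/(q+1)$, the function $\Psi$ is not $C^\alpha$ on $\mathcal Y_D$, nor on any resolution that is an isomorphism over $w\ne0$.*
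2. *$\sup|\Phi_k-\Phi|\ge \frac{\log k}{2k}-\frac Ck$.*

The singularities in Theorems 1 and 2 need not be isolated. All points are of klt type if $\mathcal Y$ is toric, or if $\mathcal Y$ is $\mathbb Q$-Gorenstein and $(\mathcal Y,\mathcal Y_0)$ is log canonical. The second class contains the special test configurations, which suffice to test K-stability of Fano manifolds [LX]. I do not know whether Theorem 1 holds at points that are not of klt type.

The main step is a local criterion, Theorem 4: on a klt space, a polynomial bound for weighted Bergman kernels implies that the weight is Hölder continuous. The criterion also gives Hölder continuity of singular Kähler–Einstein potentials on polarized klt varieties (Section 7).

## 2. The criterion and the tools

In Sections 2–4, $Y\subset\mathbb C^N$ is a closed normal affine variety of dimension $m\ge2$. We assume that $(Y,\Delta)$ is klt with $\Delta\ge0$, and that $\mathcal O(r(K_Y+\Delta))$ has a generator $\sigma$. Put
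$$\mu=|\sigma|^{2/r},\qquad B(y,\rho)=\{z\in Y:|z-y|<\rho\}.$$

**Theorem 4.** *Let $u$ be a bounded plurisubharmonic (psh) function on an open set $\Omega\subset Y$. Suppose there is $N_0$ such that*
$$|f(y)|^2e^{-ku(y)}\le (k/\rho)^{N_0}\int_{B(y,\rho)}|f|^2e^{-ku}\,d\mu \tag{B}$$
*for all integers $k\ge2$, all balls $B(y,\rho)\subset\Omega$ with $\rho\le1$, and all $f\in\mathcal O(B(y,\rho))$. Then $u$ is locally Hölder continuous.*

Since $\Delta\ge0$, the ratios $(dz_{i_1}\wedge\dots\wedge dz_{i_m})^{r}/\sigma$ are regular. So $\mu$ locally dominates a positive multiple of the Euclidean volume of $Y$. This has two consequences.

- By normality, a function that is holomorphic off a hypersurface and locally in $L^2(\mu)$ extends holomorphically.
- By Lelong's lower bound for the volume of balls, $|z-y|^{-2m}$ is not $\mu$-integrable near $y$.

### $L^2$ estimates

We work on Stein manifolds $M$ obtained from a Stein open subset of $Y$ by removing the zero set of a regular function that vanishes on $Y_{\rm sing}\cup\operatorname{Supp}\Delta$. On $M$, the measure $\mu$ defines a flat metric on $-K_M$. So the $L^2$ theorems for $(m,0)$-forms apply to functions, with the measure $\mu$.

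Besides Hörmander's estimate, we use the Ohsawa–Takegoshi theorem [D1] in the following form.

**(OT)** Let $x_1,\dots,x_m\in\mathcal O(M)$ be local coordinates at every point, with $|(x_2,\dots,x_m)|<1$, and let $\varphi$ be psh. A holomorphic function $f$ on the curve $\{x_2=\dots=x_m=0\}$ has an extension $F\in\mathcal O(M)$ with
$$\int|F|^2e^{-\varphi}dV(x)\le C_m\int|f|^2e^{-\varphi}dA(x_1).$$
The analogous statement holds for extension from the origin of the unit disc.

The next lemma is the usual intermediate step in proofs of such theorems; compare [D2]. Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$.

**Lemma 5.** *Let $\varphi$ be psh on $M$, let $\psi\le-3$ be smooth and psh, and let $t\le-3$. There is $F\in\mathcal O(M)$ such that, with an absolute constant $C$,*
$$\int_M\frac{|F-\chi(\psi-t)|^2}{\max(\psi,t)^2}e^{-\varphi}d\mu\le C\int_{\{t-1<\psi<t\}}e^{-\varphi}d\mu .$$

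*Proof.* The twisted $\bar\partial$-estimate [D1, §3] says the following. Let $\eta,\lambda$ be smooth, bounded and positive, and suppose that
$$\Theta=\eta\, i\partial\bar\partial\varphi-i\partial\bar\partial\eta-\lambda^{-1}i\partial\eta\wedge\bar\partial\eta\ge0 .$$
Then, for a $\bar\partial$-closed $(0,1)$-form $\beta$, the equation $\bar\partial h=\beta$ has a solution with
$$\int(\eta+\lambda)^{-1}|h|^2e^{-\varphi}d\mu\le2\int|\beta|_\Theta^2e^{-\varphi}d\mu.$$

Take $s=-\log(e^\psi+e^t)\ge2$, $\eta=s+\log s$ and $\lambda=(1+s)^2$. Then
$$\Theta\ge-i\partial\bar\partial s\ge\frac{e^{\psi+t}}{(e^\psi+e^t)^2}\,i\partial\psi\wedge\bar\partial\psi,\qquad \eta+\lambda\le4\max(\psi,t)^2 .$$
For $\beta=\bar\partial\chi(\psi-t)$, the norm $|\beta|_\Theta$ is bounded by an absolute constant and vanishes outside $\{t-1<\psi<t\}$. Put $F=\chi(\psi-t)-h$. Non-smooth $\varphi$ are handled by decreasing approximation on a Stein exhaustion. ∎

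### Subanalytic functions

"Subanalytic" means globally subanalytic. Such functions are finite but need not be continuous. We use cell decomposition, definable choice and polynomial boundedness [vdDM].

Following Cluckers and Miller, call a function *constructible* if it is a polynomial in subanalytic functions and logarithms of positive subanalytic functions. Such a function is bounded by a subanalytic one, since $|\log a|\le a+1/a$. We need two results, [CM, Theorem 1.3 and Proposition 1.5].

**(CM1)** If $f(y,x)$ is constructible and integrable in $x$ for every $y$, then $\int f(y,x)\,dx$ is constructible.

**(CM2)** If $f(y,R)$ is constructible and tends to $0$ as $R\to\infty$ for every $y$, then there are $\kappa>0$ and a subanalytic $g$ such that $|f(y,R)|\le R^{-\kappa}$ for $R>g(y)$.

## 3. Algebraic preparation

Fix a compact semialgebraic set $K\subset\Omega$ and $\rho_0\in(0,1]$ such that $B(y,\rho_0)\subset\Omega$ for all $y\in K$. To each $y\in K$ we attach a family of discs and a divisorial valuation. The constants will depend on $y$, but only subanalytically.

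### 3.1. Discs through $y$

Fix an orthogonal projection $p:Y\to\mathbb C^m$ that is finite, say of degree $q$. Choose a polynomial $Q\ne0$ such that $p$ is étale over $\{Q\ne0\}$ and $Q\circ p$ vanishes on $\operatorname{Supp}\Delta$. Over $\{Q\ne 0\}$ we have $\mu=W\,p^*dV$ with $\log W$ pluriharmonic. After replacing $Q$ by a power, $W\le C|Q\circ p|^{-2}$ on bounded sets. Put
$$d=\deg Q,\qquad J=qd+2.$$

Let $Q_y$ be the lowest nonzero homogeneous part of $x\mapsto Q(p(y)+x)$, and let $\|Q_y\|$ be its maximum modulus on the unit sphere. Call a unit vector $\theta\in\mathbb C^m$ *good* if
$$|Q_y(\theta)|\ge(8d+8)^{-d}\|Q_y\|.$$

Let $3\delta(y)$ be the minimum of $\rho_0$ and the distances from $y$ to the other points of $p^{-1}(p(y))$. There is a positive semialgebraic function $\rho=\rho(y)\le\delta(y)$ such that:

- $|p(z)-p(y)|\ge\rho$ for all $z\in Y$ with $|z-y|=\delta(y)$;
- $|Q(p(y)+s\theta)|\ge\rho|s|^d$ for all good $\theta$ and all $|s|\le\rho$.

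The second condition holds once $\rho$ is at most a small constant times $\|Q_y\|$.

For $r\le\rho$ put
$$U(r)=\{z\in B(y,\delta(y)):|p(z)-p(y)|<r\},\qquad U=U(\rho).$$
Then $U(r)\supset B(y,r)$. The map $p$ makes $U(r)$ a branched cover of a ball, of degree at most $q$, and $y$ is the only point over the centre.

For good $\theta$, let $C_\theta=U\cap p^{-1}(p(y)+\mathbb C\theta)$. Then $C_\theta\setminus\{y\}$ is an unramified cover of a punctured disc. So each of its components is the isomorphic image of $\mathbb D\setminus\{0\}$ under a holomorphic map
$$\gamma:\mathbb D\to U,\qquad\gamma(0)=y,\qquad p(\gamma(\zeta))=p(y)+\rho\zeta^b\theta,\qquad 1\le b\le q .$$
We call these maps *good discs*.

### 3.2. A divisor over $y$

We use the Kawamata–Shokurov tie-breaking trick. Take a projective log resolution $\pi:\tilde Y\to Y$ of $(Y,\Delta,\mathfrak m_y)$ carrying an effective exceptional divisor $G$ with $-G$ relatively ample. Let $E_i$ be the components of the associated simple normal crossing divisor, and let $A_i$ be their log discrepancies. **The klt hypothesis says that all $A_i>0$.**

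Write $\mathfrak m_y\mathcal O_{\tilde Y}=\mathcal O(-G_0)$. For small rational $\epsilon>0$, the divisor $G_0+\epsilon G=\sum m_iE_i$ is anti-ample, and $\min A_i/m_i$ is attained only by components lying over $y$. Slightly increase the coefficient of one minimizer $E$, keeping it rational. Then $E$ is the only minimizer and the divisor is still anti-ample.

A multiple of $-\sum m_iE_i$ is generated by regular functions $g_l$ on $Y$. For a suitable rational $\lambda>0$, the psh function
$$\psi=\lambda\log\sum|g_l|^2$$
has coefficient $A:=A_E$ along $E$, and coefficient less than $A_i$ along every other $E_i$.

Thus $\pi^*(e^{-\psi}\mu)$ is locally integrable off $E$. Near $E=\{\zeta_1=0\}$, in adapted coordinates,
$$\begin{aligned}\psi\circ\pi&=A\log|\zeta_1|^2+\sum_{i\ge2}\beta_i\log|\zeta_i|^2+\text{smooth},\\ \pi^*(e^{-\psi}\mu)&=a(\zeta)\,|\zeta_1|^{-2}\prod_{i\ge2}|\zeta_i|^{-2b_i}\,dV,\end{aligned}\tag{1}$$
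where $b_i<1$ and $a$ is smooth and positive. Let $E^\circ$ be $E$ minus the other $E_i$.

Let $V\subset B(y,\rho_0)$ be a ball centred at $y$, and put $\Sigma_t=V\cap\{t-1<\psi<t\}$. For fixed $\zeta'=(\zeta_2,\dots,\zeta_m)$, the slice of $\Sigma_t$ lies in an annulus whose modulus is bounded uniformly in $t$ and $\zeta'$. For almost every $\zeta'$, this annulus shrinks to $0$ as $t\to-\infty$. By dominated convergence,
$$\lim_{t\to-\infty}\int_{\Sigma_t}g\,e^{-\psi}d\mu=\int_Eg\,d\nu \tag{2}$$
for bounded measurable $g$ on $\pi^{-1}(V)$ that are continuous at the points of $E^\circ$. Here $\nu$ is a finite positive measure on $E$. It is locally a constant multiple of $a(0,\zeta')\prod_{i\ge2}|\zeta_i|^{-2b_i}dV(\zeta')$.

The same argument gives
$$\lim_{t\to-\infty}\int_{\Sigma_t}|u-u(y)|\,e^{-\psi}d\mu=0 .\tag{3}$$
Indeed, on each slice $u\circ\pi-u(y)$ is bounded, subharmonic and zero at $\zeta_1=0$. Its circular means are nonnegative and its upper limit at $0$ is at most $0$. Hence the circular means of its absolute value tend to $0$.

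For a holomorphic germ $f$ at $y$, put $v(f)=\operatorname{ord}_E(f\circ\pi)$. If $v(f)\ge j$, then $|f|e^{-j\psi/2A}$ extends continuously to $E^\circ$. Denote its restriction to $E^\circ$ by $[f]_j$. This function depends only on $f$ modulo $\{v>j\}$.

**Proposition 6.** *There are an integer $J'\ge J$, constants $c\in(0,1]$ and $\kappa>0$, and a subanalytic function $H\ge2+1/\rho$ on $K$ with the following property. Let $\mathcal P$ be the space of polynomials on $\mathbb C^N$ of degree less than $J'$, with a fixed Hermitian norm. For each $y\in K$, the data above can be chosen so that $\psi\le-3$ on $B(y,\rho_0)$, $cJ'\le A/2$, and:*

*(a) $\nu(E)\le H(y)$.*

*(b) If $v(f)\ge J'$, then $f\in\mathfrak m_y^J$.*

*(c) If $0\le j<J'$ and $v(f)\ge j$, then there is $P\in\mathcal P$ with $v(f-P)>j$ and*
$$\|P\|^\kappa I_j(f)\le H(y),\qquad\text{where}\quad I_j(f)=\int_E(1+[f]_j^2)^{-c}\,d\nu .$$

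*Proof.* Let $Z\subset Y$ be closed and irreducible. Its generic point defines a closed point of the base change of $Y$ to $\overline{\mathbb C(Z)}$. The construction of $\pi$, $E_i$, $g_l$ is algebraic, so we may perform it at that point. Spreading out gives a family of such data over a variety $T$ dominating $Z$. After shrinking $T$, every fibre has the properties of §3.2, with the same rational coefficients.

For $j\ge J$, let $T_j\subset T$ be the set of parameters for which $v(f)\ge j$ implies $f\in\mathfrak m_y^J$. It is enough to test polynomials of degree less than $j$, so $T_j$ is Zariski constructible. Izumi's inequality $v\le C\operatorname{ord}_{\mathfrak m_y}$ [Iz] shows that the $T_j$ cover $T$. Since $\mathbb C$ is uncountable, one of them contains a dense open set. Shrink $T$ to that set.

By Noetherian induction, finitely many such families cover $Y$. This gives $J'$, statement (b), and a rational $c$ with $cJ'\le A/2$. Choose a parameter for each $y\in K$ semialgebraically. Rescale the $g_l$ by a positive semialgebraic function of $y$ so that $\psi\le-3$ on $B(y,\rho_0)$.

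Now $E$, the density of $\nu$, and the functions $[P]_j$ form semialgebraic families. By cell decomposition, integrals over $E$ and its powers are Lebesgue integrals of semialgebraic families of functions. Hence (CM1) gives (a).

For (c), let $\mathcal P_j$ be the orthogonal complement of $\{v>j\}$ in $\{P\in\mathcal P:v(P)\ge j\}$. Projecting a Taylor polynomial of $f$ gives $P\in\mathcal P_j$ with $v(f-P)>j$, so $I_j(f)=I_j(P)$. We may assume $\mathcal P_j\ne0$. With $\ell=\dim\mathcal P$, define
$$\Gamma(x_1,\dots,x_\ell)=\min_{P\in\mathcal P_j,\ \|P\|=1}\ \max_i\,[P]_j(x_i)\qquad\text{on }(E^\circ)^\ell .$$
Leading terms along $E$ embed $\mathcal P_j$ in the space of sections of a line bundle on the connected manifold $E$. Therefore $\Gamma>0$ almost everywhere. Moreover,
$$I_j(P)^\ell\le\int_{E^\ell}(1+R^2\Gamma^2)^{-c}\,d\nu^{\otimes\ell},\qquad R=\|P\| .$$
By (CM1), the right side is a constructible function of $(y,R)$. It tends to $0$ as $R\to\infty$ by dominated convergence. By (CM2), $I_j(P)\le\|P\|^{-\kappa}$ whenever $\|P\|>g(y)$, for some rational $\kappa>0$ and some subanalytic $g\ge1$. For the remaining $P$, we have $\|P\|^\kappa I_j(P)\le g(y)^\kappa\nu(E)$. There are only finitely many $j$, so (c) follows after enlarging $H$. ∎

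## 4. Proof of Theorem 4

Fix $y\in K$ and write $H=H(y)$. Subtract a constant so that $u(y)=0$; this does not affect (B). In this section, constants $C$ are independent of $y$ and $k$. We write
$$a\lesssim b\quad\text{if}\quad a\le(kH)^Cb.$$

### Step 1. Large leading coefficients give large Bergman kernels

**Lemma 7.** *Let $V\subset B(y,\rho_0)$ be a ball centred at $y$, and let $0\le j<J'$. Let $f\in\mathcal O(V)$ satisfy $v(f)\ge j$ and $|f|^2\le e^{ku}$. Then there is $F\in\mathcal O(V)$ with*
$$F(y)=1,\qquad \int_V|F|^2e^{-ku}d\mu\le C\,I_j(f).$$

*Proof.* Consider the weight
$$\begin{aligned}\varphi&=c\log\big(|f|^2+e^{ku+j\psi/A}\big)+(1-c)ku+(1-cj/A)\psi\\&=ku+\psi+c\log\big(1+|f|^2e^{-ku-j\psi/A}\big).\end{aligned}$$
The first line shows that $\varphi$ is psh and that $\varphi\le ku+\psi/2+1$.

For fixed $k$, the function $u\mapsto e^{-ku}(1+Re^{-ku})^{-c}$ is Lipschitz on bounded sets, uniformly in $R\ge0$. So the second line, together with (2) and (3), gives
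$$\lim_{t\to-\infty}\int_{\Sigma_t}e^{-\varphi}d\mu=I_j(f).$$

Apply Lemma 5 on $V$, minus a hypersurface that also contains the poles of $\psi$. Call the resulting function $F_t$. Since $e^{-\psi/2}\psi^{-2}$ has a positive absolute lower bound, and $\int\chi(\psi-t)^2e^{-ku}d\mu\to0$, we obtain
$$\limsup_{t\to-\infty}\int_V|F_t|^2e^{-ku}d\mu\le C\,I_j(f).$$
In particular, $F_t$ extends holomorphically to $V$.

Near $y$ we have $\chi(\psi-t)=1$, so $|F_t-1|^2e^{-\varphi}$ is $\mu$-integrable there. Near a point of $E^\circ$, the difference $\varphi-\psi$ is bounded and $\pi^*(e^{-\psi}\mu)$ has infinite mass by (1). Hence $F_t(y)=1$. Since $I_j(f)>0$, we may take $F=F_t$ with $t$ sufficiently negative. ∎

Apply the lemma with $f=0$ and $V=B(y,\rho_0)$. By Proposition 6(a) and (B), we obtain a holomorphic function $S$ with
$$S(y)=1,\qquad |S|^2\lesssim e^{ku}\quad\text{on }B(y,\rho_0/2)\supset U.\tag{4}$$

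### Step 2. Bounds for jets

Let $B=B(y,\rho/2)$, and put $\|f\|_k=\sup_B|f|e^{-ku/2}$.

**Lemma 8.** *If $f\in\mathcal O(B)$ and $\|f\|_k<\infty$, there is $P\in\mathcal P$ with $f-PS\in\mathfrak m_y^J$ and $\|P\|\lesssim\|f\|_k$.*

*Proof.* Suppose that $v(f)\ge j$, where $j<J'$, and that $\|f\|_k=1$. Apply (B) to the function $F$ given by Lemma 7. This yields $1\lesssim I_j(f)$. By Proposition 6(c), there is $P_j\in\mathcal P$ with $v(f-P_j)>j$ and $\|P_j\|\lesssim1$. By (4),
$$v(f-P_jS)>j,\qquad\|f-P_jS\|_k\lesssim1.$$
Repeat this for $j=0,\dots,J'-1$, rescaling at each step, and apply Proposition 6(b). The number of steps does not depend on $y$ or $k$. ∎

### Step 3. Reduction to one variable

Let $\gamma$ be a good disc in $C_\theta$, and put $\phi=u\circ\gamma$. We claim that
$$|g'(0)|^2\lesssim\int_{\mathbb D}|g|^2e^{-k\phi}dA\qquad\text{for all }g\in\mathcal O(\mathbb D)\text{ with }g(0)=0.\tag{5}$$

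Assume that the integral is finite. Define a function on $C_\theta\setminus\{y\}$ to be $\zeta^{qd}g(\zeta)$ on the component parametrized by $\gamma$, and zero on the other components. By §3.1,
$$W\circ\gamma\le H^C|\zeta|^{-2qd}.$$
Apply (OT) on $U\setminus\{Q\circ p=0\}$ with the weight $ku-\log W$. As coordinates, take the components of $p-p(y)$ in a unitary basis beginning with $\theta$. We obtain $F\in\mathcal O(U)$ with
$$F\circ\gamma=\zeta^{qd}g,\qquad\int_U|F|^2e^{-ku}d\mu\lesssim\int_{\mathbb D}|g|^2e^{-k\phi}dA .$$
By (B), $\|F\|_k^2$ satisfies the same bound.

Let $P$ be the polynomial that Lemma 8 gives for $F$. Since $J=qd+2$ and $S(y)=1$,
$$P\circ\gamma=g'(0)\zeta^{J-1}+O(\zeta^J).$$
Cauchy's inequality gives $|g'(0)|\le\sup_U|P|\lesssim\|F\|_k$. This proves (5).

### Step 4. The estimate in one variable

We show that (5) implies
$$\phi(\zeta)\le CH|\zeta|^{1/M}\qquad(\zeta\in\mathbb D),\tag{6}$$
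with $M$ independent of $y$ and $\gamma$.

Let $\tau$ be the Riesz measure of $\phi$, normalized so that $\log|\zeta|^2$ has mass one. Put
$$n(r)=\tau\{|\zeta|<r\},\qquad \phi_r(\zeta)=\int_{|a|<r}\log|\zeta-a|^2\,d\tau(a).$$
Since $|\phi|\le C$, Jensen's formula gives $n(r)\le C/\log(1/r)$.

Let $r\le1/8$, and suppose that $k\,n(4r)\le1/2$. The function $\phi-\phi_r$ is subharmonic. By (OT), there is $h\in\mathcal O(\mathbb D)$ with $h(0)=1$ and
$$I:=\int_{\mathbb D}|h|^2e^{-k(\phi-\phi_r)}dA\le Ce^{k\phi_r(0)}\le Cr^{2kn(r)} .$$
We estimate the norm of $g=\zeta h$ on two regions.

- On $\{|\zeta|\ge2r\}$ we have $|\zeta|^2e^{-k\phi_r}\le|\zeta|^2(|\zeta|/2)^{-1}\le2$.
- On $\{|\zeta|<4r\}$ the function $\phi-\phi_{4r}$ is harmonic, and $\phi_{4r}\le\phi_r$. The mean value inequality therefore gives $|\zeta h|^2e^{-k(\phi-\phi_{4r})}\le CI$ on $\{|\zeta|<2r\}$. Also $\int_{|\zeta|<2r}e^{-k\phi_{4r}}dA\le C$, by convexity of the exponential and the bound $k\,n(4r)\le1/2$.

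Thus $\int|g|^2e^{-k\phi}dA\le Cr^{2kn(r)}$, while $g'(0)=1$. By (5),
$$k\,n(4r)\le\tfrac12\quad\Longrightarrow\quad k\,n(r)\log(1/r)\le C_1\log(kH).\tag{7}$$

Put $r_i=(2^iH)^{-M}$ for $i\ge1$. Choose $M\ge\max(4C_1,3)$ large enough that $n(r_1)\le1/4$; the bound from Jensen's formula allows a uniform choice. If $n(r_i)\le2^{-i-1}$, then (7) with $k=2^i$ and $r=r_{i+1}$ gives $n(r_{i+1})\le2^{-i-2}$. By induction,
$$n(r)\le CHr^{1/M}\qquad(r\le1/2).$$

The harmonic function $\phi-\phi_{1/2}$ has bounded $L^1$ norm on $\{|\zeta|<1/2\}$, so its gradient is bounded on $\{|\zeta|\le1/4\}$. For $|\zeta|\le1/4$ it follows that
$$\begin{aligned}\phi(\zeta)&\le C|\zeta|+2\int_{|a|<1/2}\log\Big(1+\frac{|\zeta|}{|a|}\Big)d\tau(a)\\&\le C|\zeta|+2\int_0^{1/2}\frac{|\zeta|\,n(r)}{r(r+|\zeta|)}\,dr\le CH|\zeta|^{1/M}.\end{aligned}$$
For $|\zeta|>1/4$, inequality (6) follows from boundedness.

### Step 5. The upper bound near $y$

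We claim that, with $\beta=1/(qM)$,
$$u(z)\le H^C|p(z)-p(y)|^\beta\qquad(z\in U).\tag{8}$$
By (6), this holds whenever $p(z)-p(y)$ points in a good direction.

In general, put $x=p(z)-p(y)$ and $r=|x|$. We may assume $0<r<\rho/4$. Choose a unit vector $\theta_0$ with $|Q_y(\theta_0)|=\|Q_y\|$. The polynomial $s\mapsto Q_y(x+s\theta_0)$ has leading coefficient $Q_y(\theta_0)$ and at most $d$ roots. Choose $r'\in[2r,3r]$ at distance at least $r/(2d+2)$ from the moduli of all these roots.

For $|s|=r'$, the vector $x+s\theta_0$ has length between $r$ and $4r$, and it points in a good direction. The maximum principle on the compact bordered curve
$$U\cap p^{-1}\{p(y)+x+s\theta_0:|s|\le r'\}$$
now gives (8) at $z$.

### Step 6. The lower bound near $y$

We use a Schwarz lemma. If $f\in\mathcal O(U(r))$, $|f|\le1$ and $f(y)=0$, then
$$|f(z)|^q\le2^q\,|p(z)-p(y)|/r.$$
To see this, apply the usual Schwarz lemma to the non-leading coefficients of the characteristic polynomial of $f$ over the ball. They all vanish at $p(y)$.

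By (8), $ku\le1$ on $U((kH)^{-C})$. By (4), $|S|\lesssim1$ there. The Schwarz lemma then gives $|S-1|\le1/2$ on $B(y,(kH)^{-C'})$ for a suitable $C'$. Using (4) again,
$$u\ge-\frac{C\log(kH)}{k}\qquad\text{on }B(y,(kH)^{-C'}).$$
Given $z\ne y$, take the largest $k\ge2$ for which $z$ lies in this ball. If there is no such $k$, use the boundedness of $u$.

Combining the result with (8), we find $\alpha\in(0,1)$ and an integer $C$ such that
$$|u(z)-u(y)|\le H(y)^C|z-y|^\alpha\qquad\text{for all }y,z\in K.\tag{9}$$

### Step 7. Removing the dependence on $y$

We show that for every compact subanalytic set $Z\subset K$ there are $C_Z,\alpha_Z>0$ such that
$$|u(z)-u(y)|\le C_Z|z-y|^{\alpha_Z}\qquad(y\in Z,\ z\in K).$$
The case $Z=K$ is Theorem 4. We use induction on $\dim Z$.

Let $Z'$ be the closure of the set of discontinuities of $H|_Z$. If $Z'$ is empty, then $H$ is bounded on $Z$ and (9) suffices.

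Otherwise $\dim Z'<\dim Z$. The supremum of $H^C$ on $\{y\in Z:\operatorname{dist}(y,Z')\ge\epsilon\}$ is a finite subanalytic function of $\epsilon$. It is therefore $O(\epsilon^{-b})$ for some $b\ge1$.

Let $0<|z-y|\le1$, and put $\epsilon=|z-y|^{\alpha/2b}$. If $\operatorname{dist}(y,Z')\ge\epsilon$, then (9) gives $|u(z)-u(y)|\le C|z-y|^{\alpha/2}$. If not, both $y$ and $z$ lie within $2\epsilon$ of one point of $Z'$. The induction hypothesis then gives $|u(z)-u(y)|\le2C_{Z'}(2\epsilon)^{\alpha_{Z'}}$. This completes the proof of Theorem 4. ∎

## 5. Proofs of Theorems 1 and 2

Now $m=n+1$, and $\phi$ denotes $\phi_0+\Phi$. By [PS], each $\phi_0+\Phi_k$ extends to a smooth semipositive metric on $\mathcal L$, and $\phi$ extends to a locally bounded psh metric on $\mathcal L$ over $\mathcal Y_D$. We write $|s|_\phi$ for the induced norm on any power of $\mathcal L$. We use two known facts.

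**(P1)** For $1/2\le|w|\le1$, we have $|\Phi_k|\le C(1-|w|)+C/k$, and hence $|\Phi|\le C(1-|w|)$.

This follows from $\eta_i^{(k)}=O(k)$ and the Bergman kernel asymptotics for $h_0$.

**(P2)** If a psh metric on $\mathcal L$ over $\{|w|<1\}$ is at most $\phi$ on a band $\{r_1<|w|<r_2\}$, then it is at most $\phi$ on $\{|w|<r_2\}$.

Indeed, $\phi$ is the largest psh metric with boundary values at most $\phi_0$. This follows from [Be, Proposition 2.7] or [CTW, §3], together with the uniqueness theorem of [PS]. The maximum of the two metrics on $\{|w|<r_2\}$, extended by $\phi$, is a competitor.

Let $y_0\in\mathcal Y_D$ be of klt type. Since $\mathcal L$ is ample on $\mathcal Y$, there are $b\ge1$ and $\xi\in H^0(\mathcal Y,\mathcal L^b)$ such that $Y=\{\xi\ne0\}$ is an affine neighbourhood of $y_0$ as in Section 2. Put
$$Y_1=Y\cap\{|w|<1\},\qquad u=-\log|\xi|^2_\phi.$$
Let $\Omega\subset Y_1$ be a bounded open set. The function $u$ is psh on $Y_1$ and bounded on $\Omega$.

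**Lemma 9.** *There are $l\in\mathbb N$ and $C$ with the following property. Let $k\ge2$, let $B=B(y,\rho)\subset\Omega$ with $\rho\le1$, and let $f\in\mathcal O(B)$ satisfy $I=\int_B|f|^2e^{-ku}d\mu<\infty$. Then there is a holomorphic section $s$ of $\mathcal L^{b(k+l)}$ over $\mathcal Y\cap\{|w|<1\}$ such that*
$$s(y)=f(y)\,\xi(y)^{k+l},\qquad\sup|s|_\phi^2\le(k/\rho)^CI .$$

*Proof.* Let $\vartheta$ be a cutoff function supported in $B$, equal to $1$ on $B(y,\rho/2)$, with $|d\vartheta|\le C/\rho$. Solve $\bar\partial h=f\,\bar\partial\vartheta$ on $Y_1$ minus a hypersurface, using Hörmander's estimate with the weight
$$ku+m\log|z-y|^2+\log(1+|z|^2).$$
Then $F=\vartheta f-h$ extends holomorphically to $Y_1$. The pole of the weight forces $F(y)=f(y)$, and
$$\int_{Y_1}|F|^2e^{-ku}(1+|z|^2)^{-m-1}d\mu\le C\rho^{-2m-2}I .$$

Cover $\mathcal Y$ by finitely many affine charts. On such a chart, with coordinates $\zeta$ and Euclidean volume $dV$, the functions $z_i$ and $(d\zeta_{i_1}\wedge\dots\wedge d\zeta_{i_m})^r/\sigma$ are regular off $\{\xi=0\}$. Hence, for a fixed large $l$,
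$$|\xi|_\phi^{2l}\,dV\le C(1+|z|^2)^{-m-1}\mu$$
on compact subsets of the chart lying over $\{|w|\le1\}$. So $s=F\xi^{k+l}$ is locally $L^2$ and extends across $\{\xi=0\}$. For the volume form of a fixed Hermitian metric on $\mathcal Y$,
$$\int_{|w|<1}|s|_\phi^2\,dV\le C\rho^{-2m-2}I.\tag{10}$$

By (P1), $k\Phi$ is uniformly bounded on $\{1-1/k<|w|<1\}$. The mean value inequality on balls of radius comparable to $1/k$ therefore gives
$$|s|^2_\phi\le Ck^{2m}\rho^{-2m-2}I\qquad\text{on }\Big\{1-\frac2{3k}<|w|<1-\frac1{3k}\Big\}.$$
Apply (P2) to $\frac1{b(k+l)}\log|s|^2$ minus a constant. The same bound then holds on $\{|w|<1-\frac1{3k}\}$.

It remains to treat the thin collar $1-\frac1{3k}\le|w|<1$. For this we carry out the construction over a slightly larger disc. By (P1), if $C_2$ is large, then $\phi\ge\phi_0+C_2\log|w|$ for $1/2\le|w|\le1$. Extend $\phi$ to $\{|w|>1\}$ by $\phi_0+C_2\log|w|$, enlarging $C_2$ so that it exceeds all the slopes $2\eta_i^{(k)}/k$.

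The extension is psh. To see this, first extend each $\Phi_k$ to $\{|w|>1\}$ by $\Phi_k(\cdot,1)+C_2\log|w|$. The extended function is the maximum of $\Phi_k$ and $\Phi_k(\cdot,1)+C_2\log|w|$ on $X\times\mathbb C^\times$, so it defines a psh metric. Now pass to the limit.

Run the preceding argument with $\{|w|<2\}$ in place of $\{|w|<1\}$. Since $k\Phi$ is uniformly bounded on $\{\,||w|-1|<1/k\}$, the mean value inequality now gives the bound on the collar as well. ∎

**Proof of Theorem 1.** Evaluating the section of Lemma 9 at $y$ gives (B) on $\Omega$. By Theorem 4, $u$ is locally Hölder continuous on $\Omega$. Since $u-b\Psi$ is smooth, the same is true of $\Psi$. Near $|w|=1$, the function $\Psi$ is $C^{1,\alpha}$ up to the boundary by [PS]. The global statement follows by compactness. ∎

**Proof of Theorem 2.** By (P1) and (P2), $\Phi_k\le\Phi+C/k$ everywhere. The reverse inequality holds on $\{|w|\ge1-1/k\}$ by (P1).

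For the remaining points, we may assume that $k$ is large, since each $\Phi_k-\Phi$ is bounded. By compactness, we may also assume that $y$ is close to a fixed point $y_0\in K$, with $|w(y)|\le1-1/k$.

Write $k=b(k'+l)+j$ with $0\le j<b$. By Theorem 1, for a suitable $C$ the ball $B(y,k^{-C})$ lies in $Y_1$, and $k'|u-u(y)|\le1$ on it. Apply Lemma 9 on this ball, with $f=1$ and with $k'$ in place of $k$.

Multiply the resulting section by the $j$-th power of the section $S_i^{(1)}$ that is largest at $y$. Since $\Psi$ is bounded, the $\phi$-norm of this factor is bounded above everywhere and bounded below at $y$. After normalizing, we obtain a section $s$ of $\mathcal L^k$ over $\{|w|<1\}$ with
$$|s(y)|_\phi=1,\qquad\sup|s|_\phi\le k^C.$$

Since $\mathcal X=\mathcal Y$, we can write $s=\sum c_i(w)S_i^{(k)}$ with each $c_i$ holomorphic on the unit disc. By orthonormality, $\sum|c_i(w)|^2|w|^{2\eta_i^{(k)}}$ is the squared $L^2(h_0^k)$-norm of $s$ on the fibre over $w$. Let $|w|\to1$ and use (P1) and the maximum principle. This gives $\sum|c_i|^2\le k^C$ on the disc. By the Cauchy–Schwarz inequality,
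$$1\le k^C\sum_i|S_i^{(k)}(y)|_\phi^2=k^{C+n}e^{k(\Phi_k-\Phi)(y)} .$$
This is the required lower bound. ∎

## 6. Proof of Theorem 3

Let $P=[0,q]\times[0,1]$ and $f(x)=|x_1-qx_2|$. Define
$$\mathcal X=\operatorname{Proj}\bigoplus_{k\ge0}\ \bigoplus_{a\in kP\cap\mathbb Z^2}w^{f(a)}\,\mathbb C[w]\,z^a .$$
This is a normal toric test configuration, so all its points are of klt type. The algebra is generated in degree one, because $f$ is linear on each of the two lattice triangles making up $P$, and lattice polygons are normal.

Take $\phi_0=q\log(1+|z_1|^2)+\log(1+|z_2|^2)$. The monomials are orthogonal, so
$$\phi_0+\Phi_k=\frac1k\log\sum_a\binom{qk}{a_1}\binom k{a_2}|z^a|^2|w|^{2f(a)}+\frac{c_k}k,\tag{11}$$
where the constants $c_k$ are bounded.

Put $\mathsf h(s)=-s\log s-(1-s)\log(1-s)$. For $z_1z_2\ne0$, Stirling's formula gives
$$\phi_0+\Phi=\max_{x\in P}\Big(x_1\log|z_1|^2+x_2\log|z_2|^2+f(x)\log|w|^2+q\,\mathsf h(x_1/q)+\mathsf h(x_2)\Big).$$

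**Part 1.** Consider the arc $\gamma(\zeta)=(z_1,z_2,w)=(1,\zeta,\zeta)$. By properness, it extends holomorphically across $\zeta=0$, both in $\mathcal X$ and in any resolution as in the statement.

Since $x_2+f(x)>0$ on $P\setminus\{0\}$, the function $\phi_0+\Phi$ tends to $0$ along $\gamma$ as $\zeta\to0$. Restricting the maximum to $x=(qs,s)$ gives
$$(\phi_0+\Phi)(\gamma(\zeta))\ge(q+1)\log\big(1+|\zeta|^{2/(q+1)}\big).$$
On the other hand, $(\phi_0+\Phi_1)(\gamma(\zeta))=c_1+O(|\zeta|^2)$ by (11). So for small $\zeta$, the value $\Psi(\gamma(\zeta))$ exceeds its limit at $0$ by at least $|\zeta|^{2/(q+1)}$. This proves part 1.

**Part 2.** At $z=(1,1)$ and $w=1/2$ we have $\Phi=0$. By (11), $e^{k\Phi_k-c_k}$ is the expectation of $4^{-|a_1-qa_2|}$, where $a_1$ and $a_2$ are independent symmetric binomial variables. Each value of $a_1$ has probability $O(k^{-1/2})$, so this expectation is $O(k^{-1/2})$. This proves part 2. ∎

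## 7. A further application

**Theorem 10.** *Let $Z$ be a normal projective variety of dimension $m\ge2$, let $L$ be ample, and let $\theta\in c_1(L)$ be a Kähler form. Let $\varphi$ be a bounded $\theta$-psh function such that $(\theta+dd^c\varphi)^m$ has $L^p$ density, $p>1$, on a projective resolution $\tilde Z$. Then $\varphi$ is Hölder continuous near every point of klt type.*

This applies in particular to the potentials of singular Kähler–Einstein metrics, in the sense of [EGZ], on polarized klt pairs.

*Proof.* Write $\theta=dd^c\phi_0$ and $\phi=\phi_0+\varphi$. The proof of Lemma 9 up to (10), without the restriction on $w$, produces $s\in H^0(Z,L^{k'})$ with $k'=b(k+l)$. By Theorem 4, it is therefore enough to show that
$$\int_Z|s|^2_\phi\,\theta^m=1\quad\Longrightarrow\quad\sup|s|^2_\phi\le k^C.$$

We use the stability estimate of Guedj and Zeriahi [GZ, §5]. It gives $\gamma>0$ such that, for uniformly bounded $\theta$-psh functions $\varphi'$,
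$$\sup(\varphi'-\varphi)\le C\|(\varphi'-\varphi)_+\|_{L^1(\tilde Z)}^\gamma.$$

Put $g=\frac1{k'}\log|s|_\phi^2$. Then $\varphi+g$ is $\theta$-psh, and $\int g\,\theta^m\le C$ by Jensen's inequality. Hence $g\le C$, by compactness of normalized $\theta$-psh functions.

Let $a=M\log k/k'$. The set $\{g>a\}$ has $\theta^m$-measure at most $k^{-M}$. Some negative power of the density of $\theta^m$ on $\tilde Z$ is integrable. So this set has volume at most $Ck^{-\epsilon M}$ in $\tilde Z$, for a fixed $\epsilon>0$.

The stability estimate for $\varphi'=\varphi+(g-a)_+$ gives $g\le a+Ck^{-\gamma\epsilon M}$. Taking $M=1/(\gamma\epsilon)$ gives $\sup|s|_\phi^2\le k^C$. ∎
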